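\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,paralist,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\m}{\mathfrak{m}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}
\title{The Lusternik--Schnirelmann category of real Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $k$, the Grassmannian of $k$-planes in $\R^n$ has
Lusternik--Schnirelmann category $kn-O(\log n)$ and topological complexity $2kn-O(\log n)$.
For $k\ge3$ the category therefore exceeds the cup-length by a positive fraction of the dimension.

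Both results follow from a Borsuk--Ulam theorem for orthonormal $k$-frames, obtained from
an index computation in Morava $E$-theory.

The same method shows that $4rn-O(\log n)$ linear measurements are needed to recover every real
$n\times n$ matrix of rank at most $r$, for fixed $r$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Our starting point is a pair of classical facts about real projective spaces:

\begin{compactitem}
\item $\R P^{n-1}$ cannot be covered by fewer than $n$ open sets that are contractible in it,
the Lusternik--Schnirelmann theorem;
\item a subspace of the real $n\times n$ matrices with no matrix of rank one has codimension at
least $2n-O(\log n)$, a consequence of the nonimmersion theorem of Davis~\cite{Davis}.
\end{compactitem}

\noindent Each says that a bound given by counting dimensions is attained, exactly or nearly.
We ask whether this remains true when lines are replaced by $k$-planes, and rank one by rank $r$.

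\subsection*{The category problem}

Write $V_n^k$ for the Stiefel manifold of orthonormal $k$-frames in $\R^n$, and
$G^k(\R^n)=V_n^k/\mathrm O(k)$ for the Grassmannian. The \emph{category} $\cat B$ of a space $B$
is the least $c$ such that $B$ is covered by $c+1$ open sets, each contractible in $B$.
The problem is to find $\cat G^k(\R^n)$.

The dimension $k(n-k)$ is an upper bound. Berstein~\cite{Ber} showed in 1976 that, for
$2\le k\le n/2$, it is attained only when $k=2$ and $n=2^s+1$. The lower bounds that we know of
in the literature come from cup products, and go back to Berstein, Hiller~\cite{Hil} and
Stong~\cite{Sto}; see also~\cite{Pav}. For $k\ge 3$ they cannot decide even the leading term as
$n\to\infty$, for the following reason.

\begin{proposition}\label{cup}
The cup-length $\ell$ of $H^*(G^k(\R^n);\F_2)$ satisfies
$\ell\le\min\{\frac{k+2}{2}\,n,\ 2\sqrt k\,n\}$.
\end{proposition}

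\begin{proof}
The cohomology is generated by the Stiefel--Whitney classes $w_1,\dots,w_k$. It embeds in the
cohomology of the flag manifold, where the $w_i$ become polynomials in classes $t_j$ with
$t_j^n=0$. If $n\le 2^s<2n$, it follows that $w_i^{2^s}=0$. So a nonzero monomial
$\prod w_i^{a_i}$ of length $\ell$ has all $a_i<2n$. Its degree, which is at most $kn$, is then at
least $2\ell-2n$, and also at least $\sum_{j\le\ell}j/(2n)\ge\ell^2/(4n)$.
\end{proof}

\noindent Over a field of any other characteristic the cohomology is generated by Pontryagin
classes and at most one further class, and the cup-length is at most $kn/4+1$.

\subsection*{The rank problem}

Find the least codimension of a subspace of the real $n\times n$ matrices that contains no
nonzero matrix of rank at most $r$; see, for instance,~\cite{Mes}. Over $\CC$ the answer is
$2rn-r^2$, and over $\R$ this is an upper bound. With $2r$ in place of $r$, the question asks how
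many linear measurements determine every matrix of rank at most $r$. Eldar, Needell and
Plan~\cite{ENP} showed that $4rn-4r^2$ suffice when $2r\le n$, and asked whether this many are
necessary. Xu~\cite{Xu} proved that they are when $n=2^s+r$ or $n=2r+1$, but not when
$(n,r)=(4,1)$.

\subsection*{The method}

We follow the scheme of Blagojevi\'c and Karasev~\cite{BK}. To find a frame on which given odd
functions vanish, they let $\Z_2^k$ act by changing signs, treat orthogonality as further odd
equations, and show that an Euler class lies outside the Fadell--Husseini index~\cite{FH}.
For $2$-frames they also observe that the theorem of Davis improves the bound given by mod $2$
cohomology to $2n-O(\log n)$.

We obtain an improvement of this kind for every $k$ by computing in Morava $E$-theory of
height~$k$. The polynomial ring $\F_2[t_1,\dots,t_k]$ is then replaced by Drinfeld's ring of level
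structures~\cite{Dri}. This is a regular local ring of characteristic zero whose associated graded
ring is $\F_2[t_1,\dots,t_k]$. Even multinomial coefficients do not vanish in it, and each factor
$2$ costs only a bounded number of degrees.

The use of complex-oriented theories for two factors is due to Astey~\cite{Ast} and
Davis~\cite{Davis}. The Brown--Peterson homology of elementary abelian groups of higher rank was
studied by Johnson and Wilson~\cite{JW} and by Davis~\cite{Davis2}. The connection between
$E$-cohomology and level structures comes from Hopkins, Kuhn and Ravenel~\cite{HKR} and
Strickland~\cite{Str}.

\section{Statement of main results}

Throughout, $n\ge2$, and we put
\[
\lambda=\lceil\log_2n\rceil,\qquad c_k=70\,k^2\,6^k .
\]
A map on $V_n^k$ is called \emph{odd} if it changes sign whenever one vector of the frame does.

\subsection{Category type results}

All of these rest on one theorem.

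\begin{thm}\label{frames}
If $1\le m\le kn-c_k\lambda$, then every odd continuous map $V_n^k\to\R^m$ has a zero.
\end{thm}

\begin{rem}
For $k=2$ this follows from~\cite{Davis}. For every $k\ge2$ the logarithmic term is necessary.
Indeed, for $n=2^s$ Milgram~\cite{Mil} constructed nonsingular bilinear maps
$\R^n\times\R^n\to\R^{2n-s+O(1)}$. Composing $k-2$ times with multiplication of polynomials gives
an odd map $V_n^k\to\R^{kn-s+O(1)}$ without zeros.
\end{rem}

The \emph{topological complexity} $\TC(B)$ is the least $c$ such that $B\times B$ is covered by
$c+1$ open sets, on each of which the two projections to $B$ are homotopic.

\begin{thm}\label{category}
Let $1\le k<n$, and let $B=G^k(\R^n)$. More generally, let $B=V_n^k/H$, where
$H\subseteq\mathrm O(k)$ is a closed subgroup containing the diagonal matrices. Then
\begin{compactenum}[\rm(a)]
\item $kn-c_k\lambda\le\cat B\le\dim B<kn$,
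\item $2kn-c_{2k}\lambda\le\TC(B)\le2\dim B<2kn$.
\end{compactenum}
\end{thm}

\begin{rem}
Thus, for fixed $k$, the category of $G^k(\R^n)$ is asymptotic to its dimension, and every smooth
function on $G^k(\R^n)$ has at least $kn-O(\log n)$ critical points. By Proposition~\ref{cup}, the
category exceeds the mod $2$ cup-length by at least $(\frac k2-1)n-O(\log n)$.
\end{rem}

\begin{rem}
We do not find the exact value of $\cat G^k(\R^n)$, and we do not know whether its distance from
the dimension is unbounded for fixed $k$. Since $c_k$ grows exponentially, the theorem gives
nothing when $k$ is much larger than $\log n$.
\end{rem}

An arrangement of affine hyperplanes \emph{bisects} a measure if the product of the defining
affine functions is positive and negative on sets of equal measure.

\begin{cor}\label{applications}
\leavevmode
\begin{compactenum}[\rm(a)]
\item If $1\le m\le kn-c_k\lambda$, then any $m$ alternating $k$-linear forms on $\R^n$ vanish on
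a common $k$-dimensional subspace.
\item Under the same condition, any $m$ absolutely continuous probability measures on $\R^{n-1}$
are simultaneously bisected by an arrangement of at most $k$ hyperplanes.
\end{compactenum}
\end{cor}

\begin{proof}
For (a), apply Theorem~\ref{frames} to the values of the forms on a frame. For (b), apply it to
the functions $\int\prod_{j}\operatorname{sgn}\langle e_j,(x,1)\rangle\,d\mu_i(x)$. A vector $e_j$
for which the affine function is constant is discarded.
\end{proof}

\begin{rem}
Barba, Pilz and Schnider~\cite{BPS} conjectured that $k$ hyperplanes can bisect any $kd$ measures
on $\R^d$. Hubard and Karasev~\cite{HK} proved this when $d$ is a power of two, and further cases
of the bisection problem are treated in~\cite{BDKK}. Part (b) gives $kd-O(\log d)$ measures for
fixed $k$ and all $d$.
\end{rem}

\subsection{Rank type results}

Let $M_n^r$ be the set of nonzero real $n\times n$ matrices of rank at most~$r$.

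\begin{thm}\label{rank}
If $1\le m\le 2rn-c_{r+1}\lambda$, then every continuous map $\Phi\colon M_n^r\to\R^m$ with
$\Phi(-Y)=-\Phi(Y)$ has a zero. In particular, for fixed $r$ the answer to the rank problem is
$2rn-O(\log n)$.
\end{thm}

\begin{rem}
The classical argument uses the projectivization of $n$ copies of the tautological bundle over
$G^r(\R^n)$. When $n$ is a power of two this sum has trivial Stiefel--Whitney classes, and mod $2$
cohomology gives a zero only for $m<rn$.
\end{rem}

\begin{cor}
If a linear map $\R^{n\times n}\to\R^m$ is injective on the matrices of rank at most $r$, then
$m>4rn-c_{2r+1}\lambda$.
\end{cor}

\begin{proof}
Every matrix in $M_n^{2r}$ is a difference of two distinct matrices of rank at most $r$. So the
map has no zero on $M_n^{2r}$.
\end{proof}

\section{Equivariant $E$-cohomology of products of spheres}

Fix $k\ge1$ and let $G=\Z_2^k$. Let $L_i$ be the real line on which the $i$-th generator acts by
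$-1$ and the others act trivially. For $\alpha\in\F_2^k$ put
$L_\alpha=\bigotimes_{\alpha_i=1}L_i$.

\subsection{~}

Let $E$ be the Morava $E$-theory of the Honda formal group of height $k$ over $\F_2$. We use the
following standard facts; see~\cite{Rezk} and~\cite[Section~5]{HKR}.

\begin{compactenum}[\rm(E1)]
\item $E$ is a $2$-periodic multiplicative cohomology theory with $E^1(\mathrm{pt})=0$. The ring
$A=E^0(\mathrm{pt})$ is the power series ring in $u_1,\dots,u_{k-1}$ over the $2$-adic integers.

\item Complex vector bundles have Euler classes $\mathfrak e\in E^0$ and Gysin sequences. The
Euler class is multiplicative on direct sums, and vanishes if there is a nowhere zero section.
For line bundles $\mathfrak e(\xi\otimes\eta)=\mathfrak e(\xi)+_F\mathfrak e(\eta)$, where $F$ is
a formal group law over $A$.

\item With $u_0=2$ and $u_k=1$, the series $[2](z)=z+_Fz$ satisfies
\[
[2](z)\equiv u_iz^{2^i}\pmod{u_0,\dots,u_{i-1},z^{2^i+1}},\qquad 0\le i\le k .
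\]

\item $E^1(\mathrm BG)=0$ and, with $x_i=\mathfrak e(L_i\otimes\CC)$,
\[
R:=E^0(\mathrm BG)=A[[x_1,\dots,x_k]]/\langle[2](x_1),\dots,[2](x_k)\rangle .
\]
\end{compactenum}

\noindent Define
\[
x_\alpha=\mathfrak e(L_\alpha\otimes\CC),\qquad f=\prod_{\alpha\ne0}x_\alpha,\qquad
D=R/\Ann(f).
\]
Elements of $R$ and their images in $D$ are denoted by the same letters. The next statement is
essentially \cite[Proposition~4.3]{Dri}; we include its short proof.

\begin{proposition}\label{drinfeld}
The ring $D$ is a regular local ring of dimension $k$, with maximal ideal
$\m=\langle x_1,\dots,x_k\rangle$ and residue field $\F_2$. In $D$, the number $2$ is a unit
multiple of $f$.
\end{proposition}

\begin{proof}
By Weierstrass preparation, $[2](z)=U(z)P(z)$, where $U$ is a unit and $P$ is a distinguished
polynomial of degree $2^k$. Thus $R=A[x_1,\dots,x_k]/\langle P(x_1),\dots,P(x_k)\rangle$.

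Let $\Lambda$ be the set of roots of $P$ in an algebraic closure of the fraction field of $A$.
The domain $A'=A[\Lambda]$ is finite over $A$, so it is complete and local, and $\Lambda$ lies in
its maximal ideal. The invariant differential of $F$ shows that $[2]'(z)$ is twice a unit. Hence
the roots of $P$ are simple, and $(\Lambda,+_F)$ is a vector space of dimension $k$ over $\F_2$.

Every element of $R$ is represented by a polynomial of degree less than $2^k$ in each variable.
It is therefore determined by its values on $\Lambda^k$. The value of $f$ is nonzero exactly at
the ordered bases of $\Lambda$. So evaluation at the bases embeds $D$ in a product of copies of
$A'$. In particular $A\subseteq D$ is a finite extension, and $\dim D=k$. Moreover,
\begin{equation}\label{split}
P(z)=\prod_{\alpha\in\F_2^k}(z-x_\alpha)\quad\text{in }D[z],
\end{equation}
since this holds at every basis. Comparing linear terms gives $2=-U(0)f$.

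As a quotient of $A[[x_1,\dots,x_k]]$, the ring $D$ is local with residue field $\F_2$, and its
maximal ideal is generated by $u_0,\dots,u_{k-1},x_1,\dots,x_k$. Modulo
$\langle x_1,\dots,x_k\rangle$, equation~\eqref{split} gives $[2](z)=U(z)z^{2^k}$. By (E3), the
elements $u_0,\dots,u_{k-1}$ vanish in this quotient, one after another. So the maximal ideal has
$k$ generators, and $D$ is regular.
\end{proof}

\subsection{~}

The \emph{initial form} of $u\in\m^d\setminus\m^{d+1}$ is its class in $\m^d/\m^{d+1}$. By
Proposition~\ref{drinfeld},
\[
\bigoplus_{d\ge0}\m^d/\m^{d+1}=\F_2[t_1,\dots,t_k],
\]
where $t_i$ is the initial form of $x_i$. Initial forms are multiplicative. Since
$z+_Fz'=z+z'$ up to terms of degree at least two, both $f$ and $2$ have initial form
\[
\varphi=\prod_{\alpha\ne0}(\alpha_1t_1+\dots+\alpha_kt_k).
\]
This polynomial has degree $2^{k-1}$ in each variable.

\begin{proposition}\label{survive}
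Let $J=\langle x_1^{a_1},\dots,x_k^{a_k}\rangle\subset D$. Suppose that
\[
u\equiv2^v(x^\beta+2z)\pmod J,\qquad z\in\m^{|\beta|},
\]
for a monomial $x^\beta=x_1^{\beta_1}\cdots x_k^{\beta_k}$ of degree $|\beta|$. If $c\ge0$ and
$\beta_i+2^{k-1}(v+c)<a_i$ for all $i$, then $f^cu\notin J$.
\end{proposition}

\begin{proof}
We first check that the initial form of a nonzero $g\in J$ lies in
$\langle t_1^{a_1},\dots,t_k^{a_k}\rangle$. Let $J_e$ be the ideal generated by the monomials of
degree at least $e$ that are divisible by some $x_i^{a_i}$, so that $J_0=J$. If
$g\in J_e\cap\m^{e+1}$, then the coefficients of the monomials of degree $e$ in an expression for
$g$ lie in $\m$, because these monomials are independent in $\m^e/\m^{e+1}$. Hence $g\in J_{e+1}$.
By induction, $g\in J\cap\m^d$ implies $g\in J_d$, which gives the assertion.

The element $f^c2^v(x^\beta+2z)$ has initial form $\varphi^{v+c}t^\beta$. This is a nonzero
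polynomial of degree less than $a_i$ in $t_i$ for every $i$. So the element is not in $J$.
\end{proof}

\subsection{~}

We now bound the index of a product of spheres. Let $W_1,\dots,W_k$ be complex representations of
$G$, and suppose that their Euler classes $g_1,\dots,g_k$ generate an $\m$-primary ideal
$I\subset D$. Put $X=S(W_1)\times\dots\times S(W_k)$.

\begin{proposition}\label{index}
If $u\in R$ maps to zero in $E^0(\mathrm EG\times_GX)$, then $f^{3^{k-1}}u\in I$.
\end{proposition}

\begin{proof}
Since $D$ is regular of dimension $k$, the sequence $g_1,\dots,g_k$ is regular in $D$. Put
$D_j=D/\langle g_1,\dots,g_j\rangle$. Let $H_j$ be $E^0\oplus E^1$ of the Borel construction of
$S(W_1)\times\dots\times S(W_j)$, so that $H_0=R$. We construct $R$-linear maps
$\pi_j\colon H_j\to D_j$ and integers $p_j,d_j\ge0$ such that
\[
\pi_j(1)=f^{p_j},\qquad f^{d_j}\ker\pi_j=0 .
\]
For $j=0$ take the quotient map, with $p_0=0$ and $d_0=1$.

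Suppose that $\pi_{j-1}$ is given, and write $p=p_{j-1}$, $d=d_{j-1}$. The Gysin sequence gives an
exact sequence of $R$-modules
\[
0\longrightarrow H_{j-1}/g_jH_{j-1}\longrightarrow H_j\longrightarrow
\{h\in H_{j-1}:g_jh=0\}\longrightarrow0 .
\]
The last module lies in $\ker\pi_{j-1}$, because $g_j$ is not a zero divisor in $D_{j-1}$.
Hence $f^dH_j\subseteq H_{j-1}/g_jH_{j-1}$. For $h\in H_j$ choose $h'\in H_{j-1}$ representing
$f^dh$, and let $\pi_j(h)$ be the class of $\pi_{j-1}(h')$ in $D_j$. This is well defined and
$R$-linear, and $\pi_j(1)=f^{p+d}$.

If $\pi_j(h)=0$, then $\pi_{j-1}(h')=g_j\rho$ for some $\rho\in R$. So
$f^ph'-g_j\rho\cdot1$ lies in $\ker\pi_{j-1}$. It follows that $f^{p+d}h'\in g_jH_{j-1}$, that is,
$f^{p+2d}h=0$. We may therefore take $p_j=p+d$ and $d_j=p+2d$.

By induction $p_j+d_j\le3^j$, so $p_k\le3^{k-1}$. Applying $\pi_k$ to $u\cdot1=0$ proves the
proposition.
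\end{proof}

\noindent We shall use this in the following form.

\begin{proposition}\label{criterion}
Let $V$ be a direct sum of distinct nontrivial lines $L_\beta$. If
$f^{3^k}x_\alpha^\mu\notin I$ and $m\le2\mu$, then every $G$-equivariant continuous map
$X\to V\oplus L_\alpha^{\oplus m}$ has a zero.
\end{proposition}

\begin{proof}
The target embeds in the complex representation
$\bigoplus_{\beta\ne0}(L_\beta\otimes\CC)\oplus(L_\alpha\otimes\CC)^{\oplus\mu}$, whose Euler
class is $fx_\alpha^\mu$. A map without zeros would make this class vanish on
$\mathrm EG\times_GX$. Since $3^{k-1}+1\le3^k$, this contradicts Proposition~\ref{index}.
\end{proof}

\section{Proof of category type results}

\subsection{~}\label{parameters}

We choose exponents for which one coefficient in the Euler class is less divisible by $2$ than all
its neighbours. Write $\nu$ for the $2$-adic valuation and $\sigma$ for the sum of binary digits,
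so that $\nu(j!)=j-\sigma(j)$.

Put $w=6^k\lambda$. Then $c_k\lambda=70k^2w$, and
\begin{equation}\label{room}
2^{k-1}(v+3^k)\le w\qquad\text{whenever }v\le k\lambda .
\end{equation}
Assume that $n>35kw$. Choose $q=2^t$ with $8kw\le q<16kw$, and let $b$ be the largest multiple of
$q$ not exceeding $\lfloor n/2\rfloor-w-1$. Put $a=b+w+1$. Then
\begin{equation}\label{size}
2a\le n,\qquad b>\tfrac{n-1}2-17kw>0,\qquad\sigma(b)\le\lambda .
\end{equation}
Since $q$ divides $b$, we also have
\begin{equation}\label{shift}
\nu(b\pm j)=\nu(2b\pm j)=\nu(j)\qquad\text{for }0<j<q .
\end{equation}

\subsection{Proof of Theorem~\ref{frames}}

The hypothesis implies $n>70kw$, so Section~\ref{parameters} applies. Put $\mu=kb$.
By~\eqref{size},
\[
2\mu\ge kn-k-34k^2w\ge m .
\]
Take $W_i=(L_i\otimes\CC)^{\oplus a}$. Then $X=(S^{2a-1})^k$ and
$I=\langle x_1^a,\dots,x_k^a\rangle$. Let $L=L_1\otimes\dots\otimes L_k$ and
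$y=\mathfrak e(L\otimes\CC)$.

An odd map on $V_n^k$ restricts to a $G$-equivariant map $V_{2a}^k\to L^{\oplus m}$. By the Tietze
theorem and averaging over $G$, this extends to an equivariant map $\Phi$ on $X$. As in~\cite{BK},
we add the inner products as further equations, and consider the test map
\[
X\longrightarrow\bigoplus_{i<j}(L_i\otimes L_j)\oplus L^{\oplus m},\qquad
(e_1,\dots,e_k)\longmapsto\bigl((\langle e_i,e_j\rangle)_{i<j},\ \Phi(e_1,\dots,e_k)\bigr).
\]
Its zeros are orthonormal frames on which the given map vanishes. By
Proposition~\ref{criterion}, it suffices to prove that $f^{3^k}y^\mu\notin I$. This follows from
Proposition~\ref{survive}, inequality~\eqref{room} and the next claim.

\begin{claim*}
There are $v\le k\lambda$ and $z\in\m^\mu$ such that
$y^\mu\equiv2^v(x_1^b\cdots x_k^b+2z)\pmod I$.
\end{claim*}

\begin{proof}
Write $y=x_1+\dots+x_k+h$ with $h\in\m^2$. Then
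\begin{equation}\label{expansion}
y^\mu=\sum_{\varepsilon}C_\varepsilon\,x_1^{b+\varepsilon_1}\cdots x_k^{b+\varepsilon_k}h^j,
\qquad C_\varepsilon=\frac{\mu!}{j!\,\prod_i(b+\varepsilon_i)!},
\end{equation}
where $\varepsilon$ runs over the integer vectors with $\varepsilon_i\ge-b$ and
$j:=-\sum_i\varepsilon_i\ge0$. Put
\[
v=\nu(C_0)=k\sigma(b)-\sigma(kb)\le k\lambda .
\]

A term of~\eqref{expansion} lies in $I$ if some $\varepsilon_i>w$. It also lies in $I$ if $j>kw$,
because it belongs to $\m^{\mu+j}$ and $\m^{\mu+kw+1}\subseteq I$. In every remaining term,
$-2kw<\varepsilon_i\le w$ for all $i$. We show that $\nu(C_\varepsilon)>v$ for each such
$\varepsilon\ne0$.

If $\varepsilon_i=s>0$, then~\eqref{shift} gives
\[
\nu\Bigl(\frac{b!}{(b+s)!}\Bigr)=-\nu(s!)\ge-s .
\]
If $\varepsilon_i=-s<0$, then $s-1<2kw\le2^{t-2}$, so $\sigma(s-1)\le t-2$. Hence
\[
\nu\Bigl(\frac{b!}{(b-s)!}\Bigr)=\nu(b)+\nu\bigl((s-1)!\bigr)\ge t+(s-1)-(t-2)=s+1 .
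\]
Since $\nu(j!)\le j$, adding these estimates gives
\[
\nu(C_\varepsilon)-v\ \ge\ \#\{i:\varepsilon_i<0\}-\sum_i\varepsilon_i-j
\ =\ \#\{i:\varepsilon_i<0\}.
\]
A nonzero vector with $\sum_i\varepsilon_i\le0$ has a negative entry, so the right side is
positive. All terms of~\eqref{expansion} are integer multiples of elements of $\m^\mu$, and
$C_0/2^v$ is odd. The claim follows.
\end{proof}

\noindent This proves Theorem~\ref{frames}.

\subsection{Proof of Theorem~\ref{category}}

The space $B$ is a closed connected manifold. The upper bounds are the standard inequalities
$\cat B\le\dim B$ and $\TC(B)\le\cat(B\times B)$.

For the lower bounds, note that a line bundle which is trivial on each of $c+1$ open sets covering
a manifold has $c+1$ sections with no common zero. They are obtained by multiplying local
trivializing sections by a partition of unity. Let $\xi$ be the line bundle over $B$ associated
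with the character $\det$ of $H$. Since $H$ contains the diagonal matrices, a section of $\xi$
lifts to an odd function on $V_n^k$.

\smallskip

\noindent(a) The bundle $\xi$ is trivial on every set that is contractible in $B$. So there is an
odd map $V_n^k\to\R^{\cat B+1}$ without zeros. Theorem~\ref{frames} gives
$\cat B+1>kn-c_k\lambda$.

\smallskip

\noindent(b) We argue as Farber, Tabachnikov and Yuzvinsky~\cite{FTY} do for projective spaces.
If the projections $p_1,p_2\colon B\times B\to B$ are homotopic on an open set, then
$p_1^*\xi\otimes p_2^*\xi$ is trivial on it. So there is a map
$V_n^k\times V_n^k\to\R^{\TC(B)+1}$ which has no zeros and is odd in each of the $2k$ vectors.
We may assume $2k\le n$, since otherwise the asserted bound is negative. Restricting the map to
$V_n^{2k}$ and applying Theorem~\ref{frames} gives $\TC(B)+1>2kn-c_{2k}\lambda$.

\section{Proof of rank type results}

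\subsection{The test map}

Let $k=r+1$. The hypothesis of Theorem~\ref{rank} implies $n>35kw$, so we may again use the
numbers $w,q,b,a$ of Section~\ref{parameters}. Put $\mu=2rb-w-1$. By~\eqref{size},
\[
2\mu\ge2rn-2r-68rkw-2w-2\ge2rn-70k^2w\ge m .
\]
Take
\[
W_i=(L_i\otimes\CC)^{\oplus a}\quad(1\le i\le r),\qquad
W_k=\bigoplus_{i=1}^r(L_i\otimes L_k\otimes\CC)^{\oplus b}.
\]
A point of $X$ consists of unit vectors $e_1,\dots,e_r\in\R^{2a}\subseteq\R^n$ and vectors
$v_1,\dots,v_r\in\R^{2b}\subseteq\R^n$ with $\sum|v_i|^2=1$. The matrix
$Y=\sum_ie_iv_i^{\mathsf T}$ is fixed by the first $r$ generators of $G$, and changes sign under
the last one.

On the closed invariant subset of $X$ where the $e_i$ are orthonormal, we have $Y\in M_n^r$.
There $\Phi(Y)$ is an equivariant map to $L_k^{\oplus m}$. Extend it equivariantly to $X$ and add
the inner products $\langle e_i,e_j\rangle$. This gives an equivariant map
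\[
X\longrightarrow\bigoplus_{i<j\le r}(L_i\otimes L_j)\oplus L_k^{\oplus m},
\]
each zero of which yields a zero of $\Phi$.

Since $[2](x_i)=0$, we have $x_k+_Fx_i=x_k-_Fx_i$. For any formal group law, $z-_Fz'$ is a unit
multiple of $z-z'$. So the Euler classes of $W_1,\dots,W_k$ generate the ideal
\[
I=\Bigl\langle x_1^a,\ \dots,\ x_r^a,\ \prod_{i=1}^r(x_k-x_i)^b\Bigr\rangle,
\]
which is $\m$-primary. By Proposition~\ref{criterion}, it remains to show that
$f^{3^k}x_k^\mu\notin I$.

\subsection{Proof of Theorem~\ref{rank}}

We first pass to a monomial ideal. Define
\[
Q_i=\sum_{j=0}^{b+w}\binom{b+j-1}{j}x_i^jx_k^{b+w-j},\qquad Q=Q_1\cdots Q_r .
\]
The expansion of $(1-z)^{-b}$ shows that
$(x_k-x_i)^bQ_i\equiv x_k^{2b+w}\pmod{x_i^a}$. Therefore
\[
Q\cdot I\subseteq J:=\bigl\langle x_1^a,\dots,x_r^a,\ x_k^{r(2b+w)}\bigr\rangle,
\]
and it suffices to prove that $f^{3^k}x_k^\mu Q\notin J$.

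Write $j=b+\delta_i$ in the factor $Q_i$, and put $T_s=\binom{2b+s-1}{b+s}$. The terms of
$x_k^\mu Q$ are
\[
T_{\delta_1}\cdots T_{\delta_r}\;x_1^{b+\delta_1}\cdots x_r^{b+\delta_r}\;
x_k^{\,r(2b+w)-w-1-\sum_i\delta_i},\qquad -b\le\delta_i\le w .
\]
Such a term lies in $J$ unless $\sum_i\delta_i\ge-w$, and in that case $|\delta_i|\le rw<q$ for
all $i$. For $0<s<q$ we have
\[
\frac{T_s}{T_0}=\frac{2b(2b+1)\cdots(2b+s-1)}{(b+1)(b+2)\cdots(b+s)},\qquad
\frac{T_{-s}}{T_0}=\frac{b(b-1)\cdots(b-s+1)}{(2b-1)(2b-2)\cdots(2b-s)}.
\]
By~\eqref{shift}, these ratios have valuations $\nu(2b)-\nu(s)$ and $\nu(b)-\nu(s)$, and both are
positive. So, among the remaining terms, the one with $\delta=0$ has a coefficient of strictly
smallest valuation. This valuation is
\[
v=r\,\nu(T_0)=r(\sigma(b)-1)\le k\lambda .
\]
All the monomials have the same degree. Hence
\[
x_k^\mu Q\equiv2^v(x^\beta+2z)\pmod J,\qquad
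x^\beta=x_1^b\cdots x_r^b\,x_k^{\,r(2b+w)-w-1},\quad z\in\m^{|\beta|}.
\]
Each exponent of $x^\beta$ is $w+1$ less than the exponent of the corresponding generator of $J$.
Proposition~\ref{survive} and~\eqref{room} now give $f^{3^k}x_k^\mu Q\notin J$, and
Theorem~\ref{rank} is proved.

\end{document}
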